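\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\C{{\bf C}}
\newcommand\R{{\bf R}}
\newcommand\Z{{\bf Z}}
\newcommand\im{\mathop{\rm Im}}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}
\title{Intersection numbers of twisted cycles and\\ the Kawai--Lewellen--Tye relations in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We factorize the Coulomb gas (closed string) integral over $n$ points of a compact Riemann surface into holomorphic and anti-holomorphic periods, for every $n$ and every genus, and we evaluate the coefficients. For real momenta they are products of genus zero sine kernels, one for each pair of pants. In genus one we also integrate over the modulus, and obtain a bilinear form in the loop integrands of planar open strings. The proofs use twisted cycles with coefficients in a local system of infinite rank.

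\tableofcontents

\bigskip
\begin{center}{\bf Introduction}\end{center}

On the projective line, a Coulomb gas correlation function is a Hermitian form in integrals of Selberg type \cite{DF}. The matrix of this form is inverse to an intersection matrix of twisted cycles \cite{KY,HY}, which Mimachi and Yoshida evaluated in \cite{MY}. In string theory the same identity is the relation of Kawai, Lewellen and Tye (KLT) between closed and open strings \cite{KLT,Miz}. We prove such identities, with explicit coefficients, in every genus and for any number of integration variables.

Let $\Sigma$ be a compact Riemann surface of genus $g\ge1$ with marked points $p_1,\dots,p_r$, $r\ge1$. Let $X$ be the space of ordered $n$-tuples $(z_1,\dots,z_n)$ of distinct unmarked points, and put $z_{n+a}=p_a$. Each $z_a$ carries a {\it momentum} $k_a\in\C^D$, with $\sum_ak_a=0$. We write $s_{ab}=k_a\cdot k_b$, and $k_I=\sum_{i\in I}k_i$ for $I\subset\{1,\dots,n\}$. Fix a symplectic basis $A_J,B_J$, with normalized differentials $\omega_J$, period matrix $\Omega$ and prime form $E$. The Koba--Nielsen factor with {\it loop momenta} $\ell=(\ell_1,\dots,\ell_g)\in\C^{Dg}$ is \cite{DP}
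\begin{align*}
u(z,\ell)={}&\exp\Big(\pi i\sum_{J,K}\Omega_{JK}\,\ell_J\cdot\ell_K+2\pi i\sum_{J,a}\ell_J\cdot k_a\int^{z_a}\omega_J\Big)\\
&\times\prod_{a<b}E(z_a,z_b)^{s_{ab}}\prod_{i=1}^n\nu(z_i)^{-k_i^2/2}.
\end{align*}
Here $\nu$ is a meromorphic differential with its zeros and poles among the $p_a$; it serves to make $u$ a function. Only the monodromy of $u$ will be used, so $\nu$ can be forgotten on the mass shell, where the $k_i^2$ are even integers.

Suppose that $z_i$ traces the class $\sum_J(a_{iJ}A_J+b_{iJ}B_J)$ along a loop $\gamma$ in $X$. Put ${\bf a}_J=\sum_ia_{iJ}k_i$ and ${\bf b}_J=\sum_ib_{iJ}k_i$. The quasi-periodicity of $E$ \cite{Fay} and the relation $\sum k_a=0$ give
\begin{equation}\label{mon}
u(\gamma z,\ell)=\chi(\gamma)\,e^{2\pi i\,\ell\cdot{\bf a}}\,u(z,\ell+{\bf b}).
\end{equation}
The constant $\chi(\gamma)$ has modulus one if the momenta are real. Let $\check u$ be the complex conjugate of $u$, with $k$ and $\ell$ left unconjugated. It satisfies (\ref{mon}) with the first two factors inverted.

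Let $V$ be the Fr\'echet space of entire functions $f(\ell)$ such that $e^{N|\ell|}f$ is bounded on $|\im\ell|\le N$ for every $N$. Let $\Phi$ be a multi-valued holomorphic $n$-form on $X$ with values in $V$ and with the monodromy of $u$. Let $\Psi$ be an anti-holomorphic one with the monodromy of $\check u$. For instance, $\Phi$ may be $u$ times a single-valued form. The integral to be factorized is
\begin{equation}\label{closed}
\langle\Phi,\Psi\rangle=c_n\int_X\int_{\R^{Dg}}\Phi\wedge\Psi\ d\ell,\qquad c_n=(i/2)^n(-1)^{n(n-1)/2}.
\end{equation}
The inner integral is single-valued on $X$, by (\ref{mon}) and Cauchy's theorem.

The boundary of the Fulton--MacPherson compactification $\overline X$ \cite{FM} has normal crossings, and the monodromy around each of its components is a scalar. We always assume one of the following.
\begin{itemize}
\item[(N)] {\it Non-resonance.} None of these scalars is $1$.
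\item[(C)] {\it Convergence.} Where $\zeta_1\cdots\zeta_m=0$ is a local equation of the boundary, the coefficients of $\Phi$ and $\Psi$ are $O(|\zeta_1\cdots\zeta_m|^{\delta-1})$ for some $\delta>0$, in each seminorm and for bounded arguments.
\end{itemize}
Under (C) the integrals over $X$ and over arcs ending at marked points converge. Under (N) they are regularized in the usual way (\S6.2).

\medskip\noindent{\bf Notation:} Given disjoint oriented arcs, a {\it cell} $\sigma$ is a component of the space of configurations on them. We write $i<_\sigma j$ if $z_i$ and $z_j$ lie on the same arc and $z_i$ comes first. The {\it period} $\Phi_\sigma(\ell)$ is the integral of $\Phi$ over $\sigma$ with the standard loading (\S6.1), and likewise for $\Psi$.

\medskip
Suppose first that $r\ge2$. Under (C) this is no restriction, since we may add marked points of momentum zero. Let $\Gamma$ be a graph with vertices $p_1,\dots,p_{r-1}$ whose complement is a disc containing $p_r$. The dual graph $\Gamma^*$ has one loop $e^*$ at $p_r$ for each edge $e$, crossing $e$ positively.

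\begin{thm}
For arbitrary complex momenta,
$$\langle\Phi,\Psi\rangle=(2i)^{-n}\sum_{\sigma,\rho}\exp\Big(\frac{\pi i}2\sum_{i<_\rho j}\pm s_{ij}\Big)\int_{\R^{Dg}}\Phi_\sigma\,\Psi_\rho\ d\ell .$$
The sum is over the cells $\sigma$ on $\Gamma^*$ and $\rho$ on $\Gamma$ such that $z_i$ lies on $e^*$ in $\sigma$ when it lies on $e$ in $\rho$. The sign is $+$ exactly when $i<_\sigma j$.
\end{thm}

For real momenta, and any $r\ge1$, the cycles which go around the handles can be eliminated. Cut $\Sigma$ into $2g-2+r$ pairs of pants, the marked points counting as ends. We use only curves which do not separate $\Sigma$; this is always possible. Choose the $A_J$ so that they span the classes of the cuts. For a cut $c$ of class $\sum c_JA_J$, put $\ell_c=\sum c_J\ell_J$.

Identify each pair of pants with $\C-\{0,1\}$, preserving orientation, and let $t_i$ be the coordinate of $z_i$. A distribution ${\bf I}$ of the $n$ points among the pants defines an open set $X_{\bf I}\subset X$. On this set $u$ has the monodromy of
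\begin{equation}\label{Upants}
U=\prod_it_i^{\alpha_i}(1-t_i)^{\beta_i}\prod_{i<j\ \text{in the same pants}}(t_i-t_j)^{s_{ij}}.
\end{equation}
The exponent $\beta_i$ is a real constant if the end $t=1$ is a marked point. It is $\pm\ell_c\cdot k_i$ plus a real constant if this end is the cut $c$.

\begin{thm}
Assume {\rm(N)}. Let the momenta be real, with $k_I\ne0$ for all $I\neq\emptyset$. Take $v\in\R^{Dg}$ with $v_c\cdot k_I\ne0$ for all cuts $c$ and all $I\ne\emptyset$. Then
$$\langle\Phi,\Psi\rangle=\int_{\R^{Dg}+iv}\ \sum_{\bf I}\sum_{\sigma,\rho}S_0(\sigma,\rho)\,\Phi_\sigma\,\Psi_\rho\ d\ell ,$$
where $\sigma$ and $\rho$ are the cells of $X_{\bf I}$ on the arcs $(1,\infty)$ and $(0,1)$ respectively, and
\begin{equation}\label{S0}
S_0(\sigma,\rho)=(-1)^n\prod_{i=1}^n\sin\pi\Big(\beta_i+\sum_{j:\ i<_\rho j,\ j<_\sigma i}s_{ij}\Big).
\end{equation}
\end{thm}
The factor of $S_0$ belonging to one pair of pants is the genus zero KLT kernel \cite{BDSV}, with loop momenta flowing through the cuts.

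Now let $\Sigma=\C/(\Z+\tau\Z)$ with $\tau=\tau_1+i\tau_2$, and let $r=1$. Call the marked point $z_0=0$ and its momentum $k_0$. The cells on the arc $(0,1)$ are indexed by $S_n$, and their periods are the open string integrals on one boundary of the annulus. Let $[\,\cdot\,]$ be $1$ or $0$ according as the enclosed statement is true or false, and put
\begin{gather}
S_1(\sigma,\rho)=(-1)^n\!\!\sum_{m\in\Z_{>0}^n}\!\!e^{2\pi i\,\ell\cdot\sum m_ik_i}\prod_{i=1}^n\sin\pi\Big(s_{i0}m_i+\sum_{j=1}^ns_{ij}\max(0,N_{ij})\Big),\label{S1}\\
N_{ij}=m_i-m_j-[i<_\sigma j]+[i<_\rho j].\nonumber
\end{gather}
Sorting the terms by the order of the $m_i$ leaves finitely many geometric series. So $S_1$ is a rational function of the $e^{2\pi i\ell\cdot k_i}$, and it does not depend on $\tau$.

\begin{thm}
Let the momenta be real, and let $v\in\R^D$ satisfy $v\cdot k_i>0$ for $1\le i\le n$. Then, for every $\tau$,
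$$\langle\Phi,\Psi\rangle=\int_{\R^D+iv}\ \sum_{\sigma,\rho\in S_n}S_1(\sigma,\rho)\,\Phi_\sigma\,\Psi_\rho\ d\ell .$$
\end{thm}

Finally let $\tau$ vary. Suppose that the periods $\Phi^\tau_\sigma\in V$ are holomorphic in $\tau$, that the $\Psi^\tau_\rho$ are anti-holomorphic, and that the following hold.
\begin{itemize}
\item[(a)] The measure $\langle\Phi^\tau,\Psi^\tau\rangle\,d\tau_1d\tau_2$ is invariant under $PSL_2(\Z)$.
\item[(b)] $\Phi_\sigma^{\tau+1}(\ell)=e^{\pi i(\ell^2+\mu)}\,\Phi^\tau_\sigma(\ell)$ for a constant $\mu$.
\item[(c)] On the ideal quadrilateral with vertices $-1,0,1,\infty$, the norms of the periods in $L^2(\R^D+iv)$ are $O(e^{-\delta(\tau_2+1/\tau_2)})$ for some $\delta>0$.
\end{itemize}
The open string {\it loop integrands} are
$${\cal A}_\sigma(\ell)=\int_0^\infty\Phi_\sigma^{it}(\ell)\,dt,\qquad \check{\cal A}_\rho(\ell)=\int_0^\infty\Psi^{it}_\rho(\ell)\,dt.$$

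\begin{thm}
In the situation of Theorem 3, assume {\rm(a)--(c)}. If ${\cal F}$ is a fundamental domain of $PSL_2(\Z)$, then
$$\int_{\cal F}\langle\Phi^\tau,\Psi^\tau\rangle\,d\tau_1d\tau_2=\frac16\int_{\R^D+iv}\sin\pi(\ell^2+\mu)\sum_{\sigma,\rho\in S_n}S_1(\sigma,\rho)\,{\cal A}_\sigma\,\check{\cal A}_\rho\ d\ell .$$
\end{thm}
Here all moduli are integrated on both sides, as in the original KLT relation. In \S4.2 we verify the hypotheses for a family of modular integrals which determines, by analytic continuation, the one-loop four-graviton integral of the type II superstring. Note that Theorem 1 allows Lorentzian momenta, whereas Theorems 2--4 require Euclidean ones. For $g\ge2$ we do not integrate over the moduli of $\Sigma$.

The proofs rest on the following observation. When $\ell$ is moved off the real space, the monodromy along a cut no longer has modulus one. Configurations which meet a cut then contribute nothing to cohomology. On the remaining configurations the shifts in (\ref{mon}) are absent, so the local system splits into rank one systems of genus zero, one for each $\ell$.

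\medskip\noindent{\bf Relation with earlier work.}
For $g\ge1$ a small loop of $z_i$ around $z_j$ is a commutator, so no local system of rank one on $X$ has the required exponents when $n\ge2$. The bilinear relations obtained from rank one systems concern a single integration variable: see \cite{GP,BPRR} for $g=1$, and \cite{PRR} for general $g$, where the question of $g$-loop KLT relations is raised. Stieberger \cite{St} derived by contour deformation a one-loop formula of the same shape as Theorem 3, for any $n$. It requires ${\rm Re}\,\tau=0$ and leaves the integral over $\tau$ untouched; see also \cite{MS}. A field theory analogue of Theorem 4 is in \cite{HS}. To our knowledge Theorems 1, 2 and 4 are new, as is Theorem 3 for general $\tau$.

Several tools are borrowed. Local systems of the type (\ref{mon}) occur in the study of surface braid groups \cite{AK,BPS}, and twisted cycles at fixed loop momentum in \cite{CMT}. The duality between cells and products of parallel arcs is familiar from \cite{Big}. The folding of contours is that of \cite{KLT,BDSV}. The argument of \S4.1 is Haberland's \cite{Hab,PP}.

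\section{Observation of the 1D case}

Take the torus with $n=1$, and put $\xi=\ell\cdot k_1$ and $s=s_{10}$. Cut along the circle $\im z=\tau_2/2$. The monodromy along it has modulus $e^{-2\pi\im\xi}$. If $\im\xi>0$, a twisted 1-form near the circle has a unique twisted primitive. Subtracting the differential of a cut-off primitive makes the form vanish near the circle. So we may work on the open cylinder, with forms $\varphi,\psi$ of compact support and with $\ell$ fixed.

A vertical line crosses the arc $(0,1)$ once, and the bilinear relation is
$$\langle\varphi,\psi\rangle=\frac1{2i}\int_{\rm vertical}\varphi\ \int_0^1\psi .$$
Bend both halves of the vertical line to the right, until they spiral along the real circle. After $m$ turns they carry the factors $e^{2\pi im\xi}e^{\mp\pi ims}$, with opposite orientations. The coefficient of $\int_0^1\varphi\int_0^1\psi$ is therefore
$$-\sum_{m>0}e^{2\pi im\xi}\sin\pi ms=\frac{\sin\pi s}{4\sin\pi(\xi+s/2)\,\sin\pi(\xi-s/2)} .$$
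Its poles lie at $(\ell\pm k_1)^2-\ell^2\in2\Z$. They meet the real space, so the shift $iv$ cannot be omitted. We now carry out the same steps for $n$ points.

\section{$n$D case}

We use smooth forms with values in a flat bundle whose fibre is a Fr\'echet space. The Poincar\'e lemma and partitions of unity are available, so these forms compute the cohomology of the local system. For two flat bundles with a flat pairing we write $\langle\varphi,\psi\rangle=c_n\int\varphi\wedge\psi$.

\subsection{Striped surfaces and dual cycles}

\noindent{\bf Terminology:} Take finitely many strips $J\times\R$, where $J$ is an open interval, with coordinate $t=x+iy$. Glue them in pairs along their boundary half-lines $y>0$ and $y<0$, by maps $t\mapsto\pm t+{\rm const}$ which preserve $|y|$. The boundary points with $y=0$ are omitted. We call the result a {\it striped surface}.

\medskip
Examples are $\C-\{0,1\}$, with three strips, and $(\C-\Z)/\Z$, with one. For a cell $\rho$ on the arcs $y=0$, choose a point $x\in\rho$ and put
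$$L_\rho=\{(x_1+iy_1,\dots,x_n+iy_n)\mid y\in\R^n\}.$$
This product of disjoint lines is closed in the configuration space. We orient it by $dy_1\cdots dy_n$ and give it the branch continued from $\rho$.

\begin{lmm}
Let $\varphi,\psi$ be closed $n$-forms of compact support on the configuration space of a striped surface, with values in two flat bundles with a flat pairing. Then $\int_{L_\rho}\varphi$ does not depend on $x\in\rho$, and
$$\langle\varphi,\psi\rangle=(2i)^{-n}\sum_\rho\Big(\int_{L_\rho}\varphi,\ \int_\rho\psi\Big).$$
\end{lmm}
Proof. The first claim is Stokes' theorem. The maps $x+iy\mapsto x+i\varepsilon y$, $0<\varepsilon\le1$, form an isotopy of the surface. They induce an isotopy $R_\varepsilon$ of the configuration space, so $\langle\varphi,\psi\rangle=\langle\varphi,R_\varepsilon^*\psi\rangle$.

The form $\psi$ vanishes when two points are close to each other, and when one point is close to an omitted point. Hence, as $\varepsilon\to0$, the form $R_\varepsilon^*\psi$ converges uniformly on compact sets. The limit is the pull-back of $\psi|_\rho$ by $x+iy\mapsto x$ where $x$ lies in a cell $\rho$, and it is zero elsewhere.

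The limit is a multiple of $dx_1\cdots dx_n$, so only the $dy_1\cdots dy_n$ component of $\varphi$ contributes. We have
$$c_n\,dy_1\cdots dy_n\,dx_1\cdots dx_n=(2i)^{-n}\prod_i(dx_i\,dy_i).$$
Integrating first over $y$ and then over $x$ gives the formula. $\Box$

\medskip
The cycle $L_\rho$ meets $\rho$ once and misses the other cells. So to invert an intersection matrix, it is enough to express the $L_\rho$ in terms of cells.

\subsection{Removal of the cuts}

In this subsection the momenta are real. Let $V_v$ be the Banach space of continuous functions $f$ on $\R^{Dg}+iv$ with $e^{|\ell|}f$ bounded. Both monodromies act on $V_v$, and the restriction $V\to V_v$ commutes with them. By Cauchy's theorem, it also preserves the pairing given by integration in $\ell$. Write ${\cal V}_v$ for either of the two local systems with fibre $V_v$. Let $X_0=\bigsqcup X_{\bf I}$ be the set of configurations which avoid the cuts.

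\begin{lmm}
If $v_c\cdot k_I\ne0$ for all cuts $c$ and all $I\neq\emptyset$, then extension by zero gives an isomorphism $H^*_c(X_0,{\cal V}_v)\to H_c^*(X,{\cal V}_v)$.
\end{lmm}
Proof. Stratify $X-X_0$ by recording, for each point, the cut or the pair of pants on which it lies. The configurations with at least $m$ points on the cuts form a closed set. By the long exact sequences, it suffices to prove $H_c^*(Z,{\cal V}_v)=0$ for each stratum $Z$.

Choose a cut $c$ which carries a non-empty set $I$ of the points. Rotating these points together along $c$ gives a product decomposition $Z=S^1\times Z'$. Along $S^1$ we have ${\bf b}=0$ in (\ref{mon}). So the monodromy $T$ is multiplication by $e^{\pm2\pi i\ell_c\cdot k_I}$ times a constant of modulus one.

On $\R^{Dg}+iv$ this function has a constant modulus different from $1$. Thus $1-T$ is invertible on $V_v$, and $H^*(S^1,{\cal V}_v)=0$. The Leray spectral sequence of the proper map $Z\to Z'$ now gives $H^*_c(Z,{\cal V}_v)=0$. $\Box$

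\section{Evaluation}

Let $\Phi^c,\Psi^c$ be the representatives of compact support given in \S6.2.

\subsection{Evaluation on dual graphs, proof of Theorem 1}

Join $p_r$ to the corners of the polygon $\Sigma-\Gamma$. The two triangles adjacent to an edge $e$ form a strip $e\times\R$. This makes $\Sigma-\{p_1,\dots,p_r\}$ a striped surface, whose arcs $y=0$ are the edges of $\Gamma$. We take each strip to be $0<x<1$, with $e^*$ the line $x=1/2$. The coordinate $t$ need not be holomorphic, since Lemma 1 concerns smooth forms.

Apply Lemma 1 to $\Phi^c$ and $\Psi^c$. The cycle $L_\rho$ is properly homotopic to
$$y\mapsto\big(\tfrac12+\varepsilon(x_i-\tfrac12)+iy_i\big)_i\qquad(0<\varepsilon\le1).$$
Let $\varepsilon\to0$. The limit may be taken under the integral sign, because $\Phi^c$ has compact support. The region of $\R^n$ in which the $y_i$ on each strip have a given order goes to a cell $\sigma$ on $\Gamma^*$.

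If $i<_\rho j$, the argument of $t_j-t_i$ is $0$ on $\rho$. It tends to $\pi/2$ when $y_i<y_j$, and to $-\pi/2$ otherwise. Therefore
$$\int_{L_\rho}\Phi^c=\sum_\sigma\exp\Big(\frac{\pi i}2\sum_{i<_\rho j}\pm s_{ij}\Big)\Phi_\sigma ,$$
and Theorem 1 follows. $\Box$

\subsection{Evaluation of $S_0$ and $S_1$}

We consider two local systems of rank one.
\begin{itemize}
\item[(0)] The surface is a disjoint union of copies of $\C-\{0,1\}$, and the distribution of the points is fixed. The function $U$ is (\ref{Upants}), with arbitrary exponents.
\item[(1)] The surface is $(\C-\Z)/\Z$, and, with $t_0=0$,
\begin{equation}\label{Ucyl}
U=e^{2\pi i\sum\xi_it_i}\prod_{0\le i<j\le n}\big(\sin\pi(t_j-t_i)\big)^{s_{ij}}.
\end{equation}
Here the $s_{ij}$ are real, and $\xi_i=\ell\cdot k_i$ has positive imaginary part.
\end{itemize}

\begin{prp}
Let $\varphi$ and $\psi$ be closed $n$-forms of compact support, with the monodromy of $U$ and of $U^{-1}$. Then
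$$\langle\varphi,\psi\rangle=\sum_{\sigma,\rho}S(\sigma,\rho)\,\varphi_\sigma\psi_\rho ,$$
where the cells and the kernel $S=S_0$ are those of Theorem 2 in case {\rm(0)}, and the cells and $S=S_1$ are those of Theorem 3 in case {\rm(1)}.
\end{prp}
Proof. We start from Lemma 1. In case (0), suppose that $\rho$ has a point on $(-\infty,0)$ or $(1,\infty)$. Moving the outermost $x_i$ towards infinity takes $L_\rho$ off the support of $\varphi$, so $\rho$ contributes nothing. In both cases we may thus assume $x\in(0,1)^n$.

{\it Folding.} Consider the maps
$$h_{\kappa,\varepsilon}(y)=\big(x_i+\kappa|y_i|+i\varepsilon y_i\big)_i,\qquad0\le\kappa\le1,\quad0<\varepsilon\le1 .$$
They take values in the configuration space. Indeed, a collision of two points forces $y_i=y_j$ and then $x_i=x_j$, while a real point has $y_i=0$ and is $x_i$. They are proper, so the integral of $\varphi$ over $h_{1,\varepsilon}$ equals that over $h_{0,1}=L_\rho$.

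Let $\varepsilon\to0$. In case (0) the integrand is bounded, and its support in $y$ is bounded. In case (1) it is $O(e^{-2\pi\sum|y_i|\im\xi_i})$. Indeed, $\varphi$ is $U$ times a single-valued form of compact support, and on that support the $\im t_i$ and the moduli of the powers of sines are bounded. So dominated convergence applies.

Put $x_i'=x_i+|y_i|$ and $\epsilon_i={\rm sign}\,y_i$. The limit is a sum of integrals over $\{x'\mid x'_i>x_i\}$, one for each $\epsilon\in\{\pm1\}^n$, with the orientation sign $\prod\epsilon_i$.

{\it The phases.} To find the branch, follow the segment from $0$ to $y$. Suppose that $|y_i|>|y_j|$, where $y=0$ for a fixed point. Along the segment the real part of $t_i-t_j$ increases, and its imaginary part has the sign $\epsilon_i$. In the limit, the argument of the corresponding factor of $U$ changes by $-\pi\epsilon_i$ at each real zero which is passed.

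The limiting branch is therefore $\exp(-\pi i\sum\epsilon_i\theta_i)$ times the standard one at $x'$. In case (0),
$$\theta_i=\beta_i\,[x_i'>1]+\sum_{j\ \text{in the same pants}}s_{ij}\,[x_i<x_j,\ x'_j<x'_i].$$
In case (1), with $x_0=x_0'=0$,
$$\theta_i=\sum_{j=0}^ns_{ij}\max\big(0,\ \lfloor x'_i-x'_j\rfloor-\lfloor x_i-x_j\rfloor\big).$$
The $\theta_i$ do not depend on $\epsilon$, so the sum over the signs factorizes:
$$\sum_\epsilon\prod_i\epsilon_ie^{-\pi i\epsilon_i\theta_i}=(-2i)^n\prod_i\sin\pi\theta_i .$$

{\it The cells.} If some $x'_i<1$, the index with the smallest $x_i'$ has $\theta_i=0$, and the product vanishes. Only the region where all $x'_i>1$ remains. There the conditions $x'_i>x_i$ hold automatically.

In case (0) this region is the union of the cells $\sigma$ on $(1,\infty)$. With the factor $(2i)^{-n}$ of Lemma 1 we obtain (\ref{S0}).

In case (1) write $x'=m+x''$, where $m\in\Z_{>0}^n$ and $x''$ lies in a cell $\sigma$ on $(0,1)$. The difference of integer parts is $N_{ij}$ for $j\ge1$, and $m_i$ for $j=0$. Passing from $x'$ to $x''$ produces the factor $e^{2\pi i\sum m_i\xi_i}$. We obtain (\ref{S1}). $\Box$

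\subsection{End of the proofs of Theorems 2 and 3}

By Lemma 2 there are closed $V_v$-valued forms $\Phi_0,\Psi_0$ of compact support in $X_0$, which differ from $\Phi^c,\Psi^c$ by differentials of compactly supported forms. Every loop in $X_{\bf I}$ has ${\bf b}=0$. So, on a chosen sheet over $X_{\bf I}$, we may evaluate the forms at a point $\ell\in\R^{Dg}+iv$. We get forms with values in a local system of rank one and in its dual. By Stokes' and Fubini's theorems,
\begin{equation}\label{split}
\langle\Phi,\Psi\rangle=\int_{\R^{Dg}+iv}\sum_{\bf I}\big\langle\Phi_0(\ell),\Psi_0(\ell)\big\rangle_{X_{\bf I}}\,d\ell .
\end{equation}

For Theorem 2, apply case (0) of Proposition 1 to each term. It remains to identify the periods. The local system on $X_{\bf I}$ is non-resonant. At collisions with other points or with marked points this is (N). At a collision of the points $I$ with an end $c$, the monodromy has modulus $e^{\pm2\pi v_c\cdot k_I}\ne1$. So each cell $\sigma$ has a compact regularization. Since $\Phi_0-\Phi$ is exact,
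$$\int_\sigma\Phi_0(\ell)=\int_{{\rm reg}\,\sigma}\Phi_0(\ell)=\int_{{\rm reg}\,\sigma}\Phi(\ell)=\Phi_\sigma(\ell).$$
The same holds for $\Psi$, and Theorem 2 is proved.

For Theorem 3 use the single cut $\im z=\tau_2/2$. Lemma 2 applies, since $v\cdot k_I>0$. Identify the cut surface with $(\C-\Z)/\Z$ by stretching the imaginary direction, leaving a neighbourhood of the real axis fixed.

The prime form is a constant multiple of the odd theta function
\begin{equation}\label{theta}
\vartheta(z)=2q^{1/8}\sin\pi z\prod_{j\ge1}(1-q^j)(1-q^je^{2\pi iz})(1-q^je^{-2\pi iz}),\qquad q=e^{2\pi i\tau}.
\end{equation}
The infinite product has a periodic logarithm on $|\im z|<\tau_2$. Hence $u$ has the monodromy of (\ref{Ucyl}) on $X_0$, and case (1) of Proposition 1 applies to (\ref{split}). The cells on $(0,1)$ are closed in $X$. So Stokes' theorem gives $\int_\sigma\Phi_0=\int_\sigma\Phi^c=\Phi_\sigma$, and likewise for $\Psi$. This proves Theorem 3. $\Box$

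\section{Proof of Theorem 4}

\subsection{Integration over the modulus}

The series $S_1$ is bounded on $\R^D+iv$. Put
$$K(\tau,\tau')=\int_{\R^D+iv}\sum_{\sigma,\rho}S_1(\sigma,\rho)\,\Phi^\tau_\sigma\,\Psi^{\tau'}_\rho\ d\ell .$$
This function is holomorphic in $\tau$ and anti-holomorphic in $\tau'$, so it is determined by its restriction to the diagonal. By Theorem 3 that restriction is $\langle\Phi^\tau,\Psi^\tau\rangle$. Hence (a) implies that $K\,d\tau\,d\overline{\tau'}$ is invariant under the diagonal action of $PSL_2(\Z)$. By (c) and the Cauchy--Schwarz inequality, all integrals below converge absolutely, and the cusps give no boundary terms.

Let $\Delta$ be the ideal triangle with sides $e_1:\infty\to0$, $e_2:0\to1$ and $e_3:1\to\infty$. It consists of three fundamental domains. For oriented sides put
$$P(e,e')=\int_{\tau\in e}\int_{\tau'\in e'}K\,d\tau\,d\overline{\tau'},$$
and let $Q(e)$ be the part of $P(e,e)$ in which $\tau$ precedes $\tau'$.

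Each side is reversed by a modular transformation, which gives $Q(e)=P(e,e)/2$. The rotation of $\Delta$ is also modular. So $P(e_j,e_j)$, $P(e_j,e_{j+1})$ and $P(e_{j+1},e_j)$ have values $p$, $p_+$ and $p_-$ independent of $j$ modulo $3$. Cauchy's theorem gives $p+p_++p_-=0$.

Apply Stokes' theorem to the 1-form $\big(\int_\infty^{\tau}K(\tau'',\tau)\,d\tau''\big)\,d\bar\tau$. We find
\begin{align*}
\int_\Delta K(\tau,\tau)\,d\tau\wedge d\bar\tau&=\sum_jQ(e_j)+P(e_1,e_2)+P(e_1+e_2,e_3)\\
&=\tfrac32p+p_+-p=\tfrac12(p_+-p_-).
\end{align*}
The left side is $-6i\int_{\cal F}K\,d\tau_1d\tau_2$. On the right, take $p_+=P(e_3,e_1)$ and $p_-=P(e_1,e_3)$, and translate the latter by $-1$. Then
$$\int_{\cal F}K\,d\tau_1d\tau_2=\frac1{12i}\int_0^\infty\!\!\int_0^\infty\big(K(it+1,it')-K(it-1,it')\big)\,dt\,dt' .$$
By (b), the difference inserts the factor $2i\sin\pi(\ell^2+\mu)$ into the integral defining $K$. Fubini's theorem completes the proof. $\Box$

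\subsection{The modular Koba--Nielsen integral}

Let $\eta$ be Dedekind's function. The function $G(z)=|\vartheta(z)/\eta|^2e^{-2\pi(\im z)^2/\tau_2}$ is doubly periodic and modular invariant. With $d^2z$ the Lebesgue measure, put
$$W(s,w)=\int_{\cal F}\frac{d\tau_1d\tau_2}{\tau_2^2}\,\big(\tau_2^{1/2}|\eta|^2\big)^w\int_{\Sigma^n}\prod_{0\le i<j\le n}G(z_i-z_j)^{s_{ij}}\prod_{i=1}^n\frac{d^2z_i}{\tau_2}.$$
For $0<w<n+4$, set
$$D=2n+4-w,\qquad\mu=\frac1{12}\Big(w+2\sum_{i<j}s_{ij}\Big).$$
The momenta will lie in $\R^n$. As usual, a non-integral $D$ means that $\ell^2$ is replaced by $\ell^2+\lambda$, where $\ell\in\R^n$ and $\lambda>0$. The measure is then $\pi^\kappa\Gamma(\kappa)^{-1}\lambda^{\kappa-1}d\lambda\,d\ell$, with $\kappa=(D-n)/2$.

\begin{cor}
Let $k_1,\dots,k_n$ be a basis of $\R^n$, and let $v\cdot k_i>0$ for all $i$. If the $k_i$ and $v$ are small enough, depending on $n$ and $w$, then
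$$W(s,w)=\frac{2^{D/2}}6\int_{\R^D+iv}\sin\pi(\ell^2+\mu)\sum_{\sigma,\rho\in S_n}S_1(\sigma,\rho)\,{\cal A}_\sigma(\ell)\,\overline{{\cal A}_\rho(\bar\ell)}\ d\ell ,$$
where, with $\vartheta$ and $\eta$ taken at $\tau=it$,
$${\cal A}_\sigma(\ell)=\int_0^\infty dt\ e^{-\pi t\ell^2}\eta^w\int_\sigma e^{2\pi i\ell\cdot\sum k_iz_i}\prod_{0\le i<j\le n}\Big(\frac{\vartheta(|z_i-z_j|)}{\eta}\Big)^{s_{ij}}dz_1\cdots dz_n .$$
\end{cor}
Proof. Take
$$\Phi^\tau=\eta^w\,e^{\pi i\tau\ell^2+2\pi i\ell\cdot\sum k_iz_i}\prod_{i<j}\big(\vartheta(z_j-z_i)/\eta\big)^{s_{ij}}\,dz_1\cdots dz_n ,$$
and $\Psi^\tau(\ell)=\overline{\Phi^\tau(\bar\ell)}$. For small $s_{ij}$ these satisfy (C). The extra variable $\lambda$ is a parameter in Theorem 3, and it changes nothing in \S4.1.

Momentum conservation gives $(\sum k_i\im z_i)^2=-\sum_{i<j}s_{ij}(\im z_i-\im z_j)^2$. So the Gaussian integral over $\ell$ yields
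$$\langle\Phi^\tau,\Psi^\tau\rangle=(2\tau_2)^{-D/2}|\eta|^{2w}\int_{\Sigma^n}\prod G(z_i-z_j)^{s_{ij}}\prod d^2z_i .$$
This is $2^{-D/2}$ times the integrand of $W$, which proves (a). Property (b) follows from (\ref{theta}).

For (c), put $h=\tau_2+1/\tau_2$. On the quadrilateral we have three estimates.
\begin{itemize}
\item For real $z$, $e^{-Ch}\le|\vartheta(z)/(\eta\sin\pi z)|\le e^{Ch}$. This follows from (\ref{theta}) and $\sum_j|\log(1-|q|^j)|\le\pi/(12\tau_2)$.
\item $|\eta|\le Ce^{-ch}$ with $c>0$, by the transformation law of $\eta$ at the four vertices.
\item The norm of $e^{\pi i\tau\ell^2}$ in $L^2(\R^D+iv)$ is at most $C\tau_2^{-D/4}e^{\pi v^2h}$.
\end{itemize}
For small $s_{ij}$ and $v$, the decay of $\eta^w$ dominates the other factors. Thus (c) holds, and Theorem 4 applies. $\Box$

\medskip
For $\tau$ in the standard fundamental domain and $z$ in the period parallelogram centred at $0$, formula (\ref{theta}) gives $|\log G(z)|\le C\tau_2+C|\log\min(1,|z|)|$. By H\"older's inequality, $W(s,w)$ is therefore holomorphic on a tube $|{\rm Re}\,s_{ij}|<\varepsilon(w)$. The exponents allowed in Corollary 1 fill a non-empty open set of real points of this tube, so the corollary determines $W$ on the whole tube.

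For purely imaginary $s_{ij}$ the integrand is bounded, and $W(s,w)\to W(s,0)$ as $w\to0$. If $n=3$ and the momenta are massless, $W(s,0)$ is the one-loop four-graviton integral of the type II superstring, up to normalization. For these values our formulas give $D=10$ and $\mu=0$.

\section{Review of two special cases}

\subsection{Equal screening charges}

Suppose that all $k_i$ are equal, with $s_{ij}=2\gamma$, as in the minimal models. Consider a pair of pants which contains $m$ points, all with the exponent $\beta$. Fix $\rho$ and let $\sigma$ vary. The numbers of terms in the sums in (\ref{S0}) form the inversion table of $\sigma$. So they range independently over $\{0,\dots,j-1\}$, for $j=1,\dots,m$. Therefore
\begin{align*}
\sum_\sigma S_0(\sigma,\rho)&=(-1)^m\prod_{j=1}^m\sum_{c=0}^{j-1}\sin\pi(\beta+2c\gamma)\\
&=(-1)^m\prod_{j=1}^m\frac{\sin\pi(\beta+(j-1)\gamma)\,\sin\pi j\gamma}{\sin\pi\gamma}.
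\end{align*}
For symmetric integrands the periods do not depend on the orderings. Theorem 2 then gives a diagonal factorization in every genus, with one such product for each pair of pants. Up to monomials and constants, these are the factors $(1-bg^{j-1})(1-g^j)/(1-g)$ in the denominator of the self-intersection number of \cite[Theorem 1]{MY}, in the notation $b=e^{2\pi i\beta}$, $g=e^{2\pi i\gamma}$ used there.

\subsection{The constant in Theorem 4}

The following formal computation is only a check of the normalization. In Corollary 1 put $n=0$ and $w=0$. Then $D=4$ and ${\cal A}=1/(\pi\ell^2)$. With $\lambda=\ell^2$, the right side becomes
$$\frac46\int_0^\infty\frac{\sin\pi\lambda}{(\pi\lambda)^2}\,\pi^2\lambda\,d\lambda=\frac\pi3 ,$$
which is the hyperbolic area of ${\cal F}$.

\section{Appendix}

\subsection{Standard loading}

In each theorem the cells lie in an open set on which $u$ has the monodromy of an explicit product $U$.
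\begin{itemize}
\item In Theorem 1 this set is a configuration space of the open strips of \S3.1, and $U=\prod(t_i-t_j)^{s_{ij}}$, over the pairs in the same strip.
\item In Theorem 2 it is $X_{\bf I}$, and $U$ is (\ref{Upants}).
\item In Theorems 3 and 4 it is $X_0$, and $U$ is (\ref{Ucyl}).
\end{itemize}
Let $\check U$ be the conjugate of $U$, with the exponents left unconjugated. Choose a sheet over the open set, the same for both forms. Write $\Phi$ and $\Psi$ as $U$ and $\check U$ times single-valued forms, using conjugate branches.

Following \cite{MY}, we load a cell by replacing the base of each power by its absolute value. The exponential factor in (\ref{Ucyl}) is kept. A cell is oriented by the parameters of $z_1,\dots,z_n$ on their arcs, in this order. Arcs ending at a marked point are taken straight in a local coordinate, with distinct directions.

\subsection{Regularization}

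Let ${\cal V}$ be the local system of $\Phi$; the discussion for $\Psi$ is the same. In both cases (N) and (C) we obtain a closed form $\Phi^c$ of compact support. The bracket (\ref{closed}) and the periods over cells closed in $X$ are computed from $\Phi^c$ and $\Psi^c$.

Assume (N). Near a boundary point of $\overline X$, the space $X$ has the homotopy type of a torus. One generator of its fundamental group acts by a scalar different from $1$, so its cohomology with coefficients in ${\cal V}$ vanishes. Hence $H^*_c(X,{\cal V})\to H^*(X,{\cal V})$ is an isomorphism, and $\Phi^c$ is any representative of the preimage of $\Phi$. This is the regularization of \cite{CM}; it is dual to the regularization of cycles in \cite{KY}.

\begin{lmm}
Under {\rm(C)} there are closed forms $\Phi^c,\Psi^c$ of compact support, cohomologous to $\Phi,\Psi$, whose bracket and periods are the convergent integrals of $\Phi$ and $\Psi$.
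\end{lmm}
Proof. Let $\widetilde X$ be the real oriented blow-up of $\overline X$ along the boundary components. It is a compact manifold with corners, with interior $X$, and the local system extends to it. Give it the smooth structure in which $\zeta_j=\exp(-1/t_j+i\phi_j)$, with coordinates $t_j\ge0$ and $\phi_j$. Multiplying $\zeta_j$ by a unit is a smooth change of these coordinates.

With respect to the $d\zeta_j/\zeta_j$, the coefficient of $\Phi$ is holomorphic in the $\log\zeta_j$ and is $O(|\zeta_1\cdots\zeta_m|^\delta)$. By Cauchy's estimates its derivatives satisfy the same bound. So $\Phi$ is smooth on $\widetilde X$ and vanishes to infinite order on the boundary.

The forms with this property make up a complex of fine sheaves. It is exact at boundary points, as one sees by integrating in $t_1$ from $t_1=0$. It thus resolves the extension of ${\cal V}$ by zero, and computes $H^*_c(X,{\cal V})$. Consequently $\Phi=\Phi^c+d\Xi$, where $\Phi^c$ has compact support and $\Xi$ vanishes on the boundary. The same holds for $\Psi$.

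The closure of each cell is a compact submanifold with corners of $\widetilde X$, with its boundary in that of $\widetilde X$. Stokes' theorem on $\widetilde X$ and on these closures gives the assertion. $\Box$

\end{document}
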